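\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,longtable}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ci}{\mathbb{C}_\infty}
\newcommand{\ok}{\overline{k}}
\newcommand{\tpi}{\widetilde{\pi}}
\newcommand{\ttheta}{\widetilde{\theta}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Id}{Id}
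\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Multiple Hurwitz $\zeta$-values, $\Gamma$-values and periods]{Multiple Hurwitz zeta values, Gamma values and periods in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multiple Hurwitz $\zeta$-values over $\FF_q[\theta]$ at irrational algebraic arguments. If the depth one values on a given alphabet satisfy no relation coming from translation, reflection or multiplication, we prove that the values of all depths and weights on that alphabet are linearly independent. The independence holds over a field containing the periods of all $t$-motives and the values of Thakur's geometric $\Gamma$-function at all algebraic points. We also show that, over the field of periods, the $\Gamma$-values at irrational algebraic points satisfy only the standard relations.
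\end{abstract}

\maketitle

\section{Introduction: values without a motive}

Chang, Papanikolas and Yu \cite{CPY} found all algebraic relations among geometric $\Gamma$-values at rational points and Carlitz $\zeta$-values. Their proof is possible because both families are periods of $t$-motives. For such numbers, Papanikolas' theorem \cite{Pap} turns algebraic independence into the computation of a Galois group.

The $\Gamma$-function and the Hurwitz $\zeta$-functions also have values at irrational algebraic points, where no $t$-motive is available. One can ask how these values are related to each other, and whether they are related to periods at all. We treat both questions, in arbitrary depth. The second answer is negative: none of the values in Corollary~\ref{C:Words} below is even algebraic over the field of all periods.

\subsection{Geometric $\Gamma$-values}
Let $q$ be a power of a prime $p$. Put $A=\FF_q[\theta]$ and $k=\FF_q(\theta)$, and write $A_+$ for the monic polynomials. Let $\ok$ be the algebraic closure of $k$ in $\Ci$, the completed algebraic closure of $\FF_q((1/\theta))$. Write $\tpi$ for the Carlitz period, $\exp_C$ for the Carlitz exponential, and $\be(x)=\exp_C(\tpi x)$. Thakur's function \cite{Tha} is
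\[
 \Gamma(x)=\frac1x\prod_{a\in A_+}\Bigl(1+\frac xa\Bigr)^{-1}.
\]
Anderson, Brownawell and Papanikolas \cite{ABP} proved that its translation, reflection and multiplication formulas explain all algebraic relations among its values on $k\setminus A$. Wei \cite{Wei} extended this to include the arithmetic and two-variable $\Gamma$-functions, again at rational arguments. For $x\in\ok\setminus k$, the transcendence of $\be(x)$ follows from Yu's work \cite{Yu}, and results of Gelfond type are in \cite{BBT}. For $q>2$ we know of no published transcendence result on an individual value $\Gamma(x)$ at such a point.

\subsection{Multiple Hurwitz $\zeta$-values}
A \emph{letter} is a pair $(x,s)$ with $x\in\ok\setminus k$ and $s$ a positive integer. To a word $w=(x_1,s_1)\cdots(x_r,s_r)$ we attach
\[
 \zeta(w)=\sum_{\substack{a_1,\dots,a_r\in A_+\\ \deg a_1>\dots>\deg a_r}}
 \frac{1}{(x_1+a_1)^{s_1}\cdots(x_r+a_r)^{s_r}}\in\Ci .
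\]
Its depth is $r$ and its weight is $\sum s_i$. The empty word has value $1$.

Putting all $x_i=0$ in this formula gives Thakur's multiple $\zeta$-values, and in depth one the Carlitz values $\zeta_C(s)$. These are periods \cite{AT}. The algebraic relations in depth one were found by Chang and Yu \cite{CY}. In higher depth there are many linear relations, and they were determined in \cite{CCM,IKLNP}. The result of \cite{CPY} combines $\Gamma$-values with depth one.

\begin{theorem}[Chang--Papanikolas--Yu]\label{T:CPY}
Let $f\in A_+$ be nonconstant and $s\ge1$. Let $E_{f,s}$ be generated over $\ok$ by $\tpi$, the $\Gamma(r)$ with $r\in\frac1fA\setminus A$, and $\zeta_C(1),\dots,\zeta_C(s)$. Then
\[
 \trdeg_{\ok}E_{f,s}=1+\frac{q-2}{q-1}\#(A/f)^\times+s-\Bigl\lfloor\frac sp\Bigr\rfloor-\Bigl\lfloor\frac s{q-1}\Bigr\rfloor+\Bigl\lfloor\frac s{p(q-1)}\Bigr\rfloor .
\]
\end{theorem}

Classical counterparts at rational arguments have very recently been announced; see \cite{Xiang}. We make no use of them.

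\subsection{$\Gamma$-values, $\zeta$-values and periods}\label{S:Intro}
Let $\cP$ be the algebraic closure of the field generated over $k$ by the periods of all $t$-motives over $\ok$ (see \S\ref{S:Periods}). It contains $E_{f,s}$ and all multiple $\zeta$-values. Put
\[
 \cE=\overline{\cP(\be(x):x\in\ok)},\qquad
 \cG=\overline{\cE(\Gamma(x):x\in\ok\setminus k)} .
\]

We record the standard relations formally. For $s\ge1$, let $U_s$ be the $k$-vector space with generators $[x]$, $x\in\ok\setminus k$, and relations
\begin{equation}\label{E:Std}
 [x+a]=[x],\qquad \sum_{\xi\in\FF_q^\times}\xi^s[\xi x]=0,\qquad
 \sum_{\deg b<\deg g}\Bigl[\frac{x+b}{g}\Bigr]=g^s[x],
\end{equation}
where $a,b\in A$ and $g\in A_+$. Let $U_0$ be the $\QQ$-vector space given by \eqref{E:Std} with $s=0$. A set $\cA$ of letters is \emph{free} if, for each $s$, the symbols $[x]$ with $(x,s)\in\cA$ are linearly independent in $U_s$.

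A set $X\subset\ok\setminus k$ is \emph{reduced} if the following hold:
\begin{itemize}
\item its elements are distinct modulo $A$;
\item its image in $\ok/A$ contains no full $\FF_q^\times$-orbit;
\item if $x,x'\in X$ and $x'\in kx+k$, then $x'\in\FF_q^\times x+k$.
\end{itemize}
Any finitely many symbols can be rewritten by \eqref{E:Std} in terms of a reduced set (Lemma~\ref{L:Std}).

\begin{theorem}\label{T:Main}
Let $x_1,\dots,x_m\in\ok\setminus k$, and let $\cA$ be a set of letters.
\begin{enumerate}
\item[(a)] If $1,x_1,\dots,x_m$ are linearly independent over $k$, then $\be(x_1),\dots,\be(x_m)$ are algebraically independent over $\cP$.
\item[(b)] The values $\Gamma(x_1),\dots,\Gamma(x_m)$ are algebraically independent over $\cE$ if and only if $[x_1],\dots,[x_m]$ are linearly independent in $U_0$.
\item[(c)] The values $\zeta(w)$, for all words $w$ in $\cA$, are linearly independent over $\cG$ if and only if $\cA$ is free.
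\item[(d)] If $X$ is reduced, its symbols are linearly independent in every $U_s$, and the $\zeta(x,s)$ with $x\in X$ and $p\nmid s$ are algebraically independent over $\cG$.
\end{enumerate}
\end{theorem}

The main assertion is (c). Parts (a) and (b) describe its field of coefficients. The restriction $p\nmid s$ in (d) is needed because $\zeta(x,ps)=\zeta(x,s)^p$. For $q=2$ every $U_s$ is zero and only (a) has content.

\begin{corollary}\label{C:Words}
Let $q>2$, and let $x_1,\dots,x_m\in\ok\setminus k$ satisfy $x_i\notin kx_j+k$ for $i\ne j$. Then $1$ and the multiple Hurwitz values with arguments among the $x_i$ are linearly independent over $\cG$. Each of these values is transcendental over $\cG$, and those of weight $n$ span a space of dimension $m(m+1)^{n-1}$.
\end{corollary}

\begin{corollary}\label{C:Count}
Let $q>2$ and $x\in\ok\setminus k$. Adjoin to $E_{f,s}$ the values $\Gamma(x+r)$ and $\zeta(x+r,n)$ for $r\in\frac1fA$ and $1\le n\le s$. Then the transcendence degree in Theorem~\ref{T:CPY} increases by exactly
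\[
 q^{\deg f}\bigl(1+s-\lfloor s/p\rfloor\bigr).
\]
\end{corollary}

Here is the plan. The partial sums and products that define our values, together with approximations to a period matrix, form an orbit of a nonlinear rational map. This suggests Mahler's method \cite{Nis,AF}, which Denis \cite{Den} applied to Carlitz logarithms. However, the $N$-th point of the orbit has height of order $Nq^N$, while its distance to the limit has logarithm of order only $-q^N$. A fixed auxiliary polynomial is therefore useless for large $N$. In \S\ref{S:Crit} we let the degree grow like a power of $N$ and prove the zero estimate that this requires. The orbit is constructed in \S\ref{S:Orbit}. The relations among its coordinates are studied in \S\S\ref{S:Carlitz}--\ref{S:Series}, and \S\ref{S:Final} combines these results.

\begin{remark}
We do not treat transcendental arguments or words that mix rational and irrational arguments. For an alphabet that is not free, we do not list the relations in depth at least two.
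\end{remark}

\section{A criterion for algebraic independence}\label{S:Crit}

\subsection{Notation and preliminaries}\

\begin{longtable}{p{0.5in}@{\hspace{5pt}$=$\hspace{5pt}}p{5in}}
$\FF$ & the algebraic closure of $\FF_q$ in $\Ci$.\\
$\ttheta$ & a fixed $(q-1)$-th root of $-\theta$.\\
$\tpi$ & $\theta\ttheta\prod_{i\ge1}(1-\theta^{1-q^i})^{-1}$.\\
$D_d$ & the product of the monic polynomials of degree $d$.\\
$L_d$ & $\prod_{j=1}^d(\theta-\theta^{q^j})$.\\
$K$ & a finite extension of $k(\ttheta)$ in $\ok$.\\
$Q,\varpi$ & a power $Q=q^e$ and an element $\varpi\in K$ such that the closure of $K$ in $\Ci$ is $\FF_Q((\varpi))$.\\
$v$ & the valuation of $\Ci$ with $v(\varpi)=1$.\\
$u_n$ & $\varpi^{Q^n}$.\\
$\sigma$ & the $\Ci$-linear substitution $u\mapsto u^Q$ of $\Ci((u))$.\\
$h$ & the absolute logarithmic Weil height on $\ok$.
\end{longtable}

If $P$ is a polynomial over $\FF$ and $\alpha$ is a tuple in $K$ with $P(\alpha)\ne0$, Liouville's inequality gives
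\begin{equation}\label{E:Liou}
 v(P(\alpha))\le c_K\deg P\cdot\sum_i h(\alpha_i),
\end{equation}
where $c_K$ depends only on $K$. A nonzero Laurent series that converges on a punctured disc about $0$ vanishes at only finitely many $u_n$. So identities among such series can be checked at the $u_n$ with $n$ large.

\subsection{Interpolating series}
Let $\gamma$ be a finite tuple consisting of elements of $\Ci$ and possibly of indeterminates. Let $\fm_c(\gamma)$ be the set of series $\sum_{i\ge1}a_iu^i$ in which $a_i$ is a polynomial in $\gamma$ over $\FF$ of degree at most $ci$. This set is closed under sums, products, $\sigma$ and $u$-adic limits. Put $\fm(\gamma)=\bigcup_c\fm_c(\gamma)$.

\begin{lemma}\label{L:Interp}
Let $\gamma_0$ be a tuple in $K$, let $W=(W_1,\dots,W_l)$ be indeterminates, and let $g\in\fm(\gamma_0,W)^l$. Suppose that $w_n\to w_\infty$ in $\Ci^l$ and that $w_{n+1}=w_n+g(u_n,w_n)$ for large $n$. Then there is $w\in w_\infty+\fm(\gamma_0,w_\infty)^l$ with $w_n=w(u_n)$ for large $n$.
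\end{lemma}

\begin{proof}
Choose $c$ with $g\in\fm_c(\gamma_0,W)^l$. The map $\omega\mapsto\sigma\omega-g(u,w_\infty+\omega)$ is a $u$-adic contraction of $\fm_c(\gamma_0,w_\infty)^l$. Let $\omega$ be its fixed point and put $w=w_\infty+\omega$. The degree bound shows that $w$ converges near $0$, and $w(u_n)$ satisfies the same recursion as $w_n$. For large $n$, the map $g(u_n,\cdot)$ has Lipschitz constant less than $1$ near $w_\infty$. Hence $|w_n-w(u_n)|$ is eventually constant. It tends to $0$, so it is eventually $0$.
\end{proof}

\subsection{The criterion}
The proof below follows the usual pattern of Mahler's method. Its last step uses the principle, familiar from zero estimates such as Nishioka's \cite{Nis}, that excessive vanishing produces an invariant subvariety.

\begin{theorem}\label{T:Crit}
Let $f=(f_1,\dots,f_\nu)\in\Ci[[u]]^\nu$ and $\gamma\in\Ci^r$. Assume:
\begin{enumerate}
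\item[(i)] the coefficient of $u^i$ in each $f_j$ is a polynomial in $\gamma$ over $\FF$ of degree $O(i+1)$;
\item[(ii)] $\sigma f_j=R_j(f)/R_0(f)$, where $R_0,\dots,R_\nu$ are polynomials over $\FF$ and $R_0(f)\ne0$;
\item[(iii)] for large $n$, we have $f_j(u_n)\in K$ and $h(f_j(u_n))=O(nQ^n)$.
\end{enumerate}
Then $\trdeg_\FF\FF(f)\le1+\trdeg_\FF\FF(\gamma)$.
\end{theorem}

\begin{proof}
Put $\delta=\trdeg_\FF\FF(\gamma)$ and $\eta=1/(2\delta+2)$, and suppose that $\trdeg_\FF\FF(f)\ge\delta+2$. Write $o_n=f(u_n)$. All polynomials in this proof have coefficients in $\FF$.

Write $P(f)=\sum a_i(P)u^i$. By (i) there is an integer $c\ge1$ such that, whenever $\deg P\le S$, the coefficient $a_i(P)$ has degree at most $c(S+i)$ in $\gamma$ and
\begin{equation}\label{E:Coeff}
 v(a_i(P))\ge-c(S+i).
\end{equation}
Fix $n_0$ such that $Q^{n_0}\ge4c$, and such that (iii) holds and $R_0(o_n)\ne0$ for all $n\ge n_0$. Let $D$ be a large integer. Implied constants will not depend on $D$.

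We shall use the following observation twice.
\begin{enumerate}
\item[$(*)$] Let $\deg P\le S$, $I=\lceil SD^\eta\rceil$ and $n_0\le j\le3D^{\eta/2}$. If $v(a_i(P))\ge IQ^j$ for all $i<I$, then $P(o_j)=0$.
\end{enumerate}
Indeed, for $i\ge I$, \eqref{E:Coeff} gives $v(a_i(P)u_j^i)\ge i(Q^j-2c)$. So $v(P(o_j))\ge IQ^j/2$. If $P(o_j)$ were nonzero, \eqref{E:Liou} would give $v(P(o_j))=O(SjQ^j)$, which is smaller.

\emph{Step 1: the auxiliary polynomial.}
The polynomials in $f$ of degree at most $D$ span a space of dimension $\gg D^{\delta+2}$. Put $T=\lceil D^{1+\eta}\rceil$. The vanishing of the first $T$ coefficients amounts to $O(T^{\delta+1})=O(D^{\delta+3/2})$ linear conditions over $\FF$. So there is $P_0$ of degree at most $D$ such that $P_0(f)$ is nonzero and divisible by $u^T$. By $(*)$, we have $P_0(o_j)=0$ for $n_0\le j\le3D^{\eta/2}$.

\emph{Step 2: a gap among valuations.}
From now on let $S=D^{3^\nu}$ and $I=\lceil SD^\eta\rceil$. Let $V$ be the set of finite positive valuations of polynomials in $\gamma$ of degree at most $2cI$. Elements with distinct finite valuations are linearly independent over $\FF$, so $V$ is finite.

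Put $\Delta=(2cI(r+2))^r+1$. Suppose that $b_0,\dots,b_r$ are such polynomials in $\gamma$, with valuations in $V$ and $v(b_{j+1})\ge\Delta v(b_j)$. The $\Delta^{r+1}$ monomials $\prod b_j^{e_j}$ with $0\le e_j<\Delta$ then have distinct valuations. But they lie in a space of dimension at most $(2cI(r+2)\Delta)^r<\Delta^{r+1}$. So no such $b_j$ exist, and $V$ is covered by $r$ intervals of the form $[\mu,\Delta\mu)$.

Consequently the interval $[Q^n/2,IQ^{n+1}]$ meets $V$ for only $O(\log D)$ integers $n$. Fix $n\in[D^{\eta/2},2D^{\eta/2}]$ for which it does not meet $V$. Note that $Q^n>4cI$.

\emph{Step 3: vanishing at $o_n$ propagates.}
Let $\deg P\le S$ and $P(o_n)=0$. We claim that $v(a_i(P))>IQ^{n+1}$ for all $i<I$.

Otherwise let $i$ be the first exception. By Step 2, $v(a_i(P))<Q^n/2$. So the $i$-th term of the series for $P(o_n)$ has valuation less than $(i+\frac12)Q^n$. Earlier terms have valuation greater than $IQ^{n+1}$. By \eqref{E:Coeff}, later terms have valuation at least $(i+1)Q^n-2cI>(i+\frac12)Q^n$. Thus $P(o_n)\neq0$, a contradiction.

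The claim and $(*)$ give $P(o_{n_0})=P(o_{n+1})=0$.

\emph{Step 4: an invariant subvariety.}
Start with $Z_0=\mathbb{A}^\nu_\FF$. Suppose $Z_j$ is an irreducible $\FF$-variety through $o_n$ of degree at most $D^{3^j}$. If some polynomial of degree at most $D^{2\cdot3^j}$ vanishes at $o_n$ but not on $Z_j$, let $Z_{j+1}$ be a component through $o_n$ of its zero set in $Z_j$. By B\'ezout's inequality, $\deg Z_{j+1}\le D^{3^{j+1}}$.

The dimension drops at each step, so the process stops. We obtain a variety $Z\ni o_n$ and a number $D'\in[D,S]$ such that $\deg Z\le D'$, and every polynomial of degree at most $D'^2$ vanishing at $o_n$ vanishes on $Z$.

The variety $Z$ is the common zero set of polynomials of degree at most $D'$ \cite[Prop.~3]{Hei}. Let $P$ be one of them. By Step 3 it vanishes at $o_{n_0}$ and $o_{n+1}$. Hence
\[
 R_0^{\deg P}P(R_1/R_0,\dots,R_\nu/R_0),
\]
which has degree $O(D')$, vanishes at $o_n$ and therefore on $Z$. It follows that $o_{n_0}\in Z$, and that $o_j\in Z$ implies $o_{j+1}\in Z$ for all $j\ge n_0$.

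Finally $P_0$ vanishes at $o_n$, hence on $Z$, hence at all $o_j$ with $j\ge n_0$. This contradicts $P_0(f)\ne0$.
\end{proof}

\section{Special values as limits of an orbit}\label{S:Orbit}

\subsection{Carlitz polynomials}
We recall from \cite[Ch.~3]{Goss} the $\FF_q$-linear polynomials
\[
 \psi_N(x)=\frac1{D_N}\prod_{\deg a<N}(x+a)=\sum_{i=0}^N\frac{x^{q^i}}{D_iL_{N-i}^{q^i}} .
\]
The $\psi_N(a)$ are the coefficients of the Carlitz action of $a\in A$. This gives the identities
\begin{equation}\label{E:Psi}
 \psi_{N+1}=\frac{\psi_N^q-\psi_N}{\theta^{q^{N+1}}-\theta},\qquad
 \psi_{N+1}(\theta x)=\theta\psi_{N+1}(x)+\psi_N(x)^q .
\end{equation}
Also $1+\psi_N(x)$ is the product of $1+x/a$ over the monic $a$ of degree $N$. Put
\[
 \ell_N=1/L_N,\quad \lambda_N=\ttheta^{q^{N+1}}\ell_N,\quad
 \eps_N(x)=L_N\psi_N(x),\quad G_N(x)=\prod_{d<N}(1+\psi_d(x)).
\]
Let $H_N(w)$ be the part of the sum $\zeta(w)$ in which $\deg a_1<N$. Then
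\[
 \lambda_N\to-\tpi,\quad \eps_N(x)\to\be(x)/\tpi,\quad
 G_N(x)\to\frac1{x\Gamma(x)},\quad H_N(w)\to\zeta(w).
\]
Let $S_N(x,s)$ be the sum of $(x+a)^{-s}$ over the monic $a$ of degree $N$. We have the recursions
\begin{equation}\label{E:Rec}
\begin{aligned}
 \lambda_{N+1}&=\lambda_N(1-\theta^{1-q^{N+1}})^{-1},\\
 \eps_{N+1}(x)&=\eps_N(x)-\ell_N^{q-1}\eps_N(x)^q,\\
 G_{N+1}(x)&=G_N(x)(1+\ell_N\eps_N(x)),\\
 H_{N+1}((x,s)w)&=H_N((x,s)w)+S_N(x,s)H_N(w).
\end{aligned}
\end{equation}
Logarithmic differentiation of $1+\psi_N(x-T)$ gives
\begin{equation}\label{E:Gen}
 \sum_{s\ge1}S_N(x,s)T^{s-1}=\frac{\ell_N}{1+\psi_N(x)-\psi_N(T)} .
\end{equation}
For $N\ge i$, the coefficient of $T^{q^i}$ in $\psi_N(T)$ is
\begin{equation}\label{E:Bi}
 \frac{\ell_N^{q^i}}{D_i}\prod_{j=1}^i\bigl(\theta^{q^i}-\theta^{q^{N+j}}\bigr).
\end{equation}
Thus for large $N$, the sum $S_N(x,s)$ is a polynomial of degree $s$ in $(1+\psi_N(x))^{-1}$ with leading coefficient $\ell_N^s$. Its coefficients are fixed polynomials over $k$ in $\theta^{q^N}$ and $\ell_N$.

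For fixed algebraic arguments, $\eps_N(x)$, $G_N(x)$ and $H_N(w)$ have height $O(Nq^N)$. Indeed, each is a polynomial in $O(q^N)$ elements of height $O(N)$, of bounded degree in each of them. Also $h(\lambda_N)=O(q^N)$.

\subsection{Periods of $t$-motives}\label{S:Periods}
Let $\TT\subset\Ci[[t]]$ be the Tate algebra, with Gauss norm $\|\cdot\|$. The twist $g^{(N)}$ raises the coefficients of $g$ to the power $q^N$. Consider matrices $\Phi\in\Mat_r(\ok[t])$ and $\Psi\in\GL_r(\TT)$ such that $\det\Phi$ is a nonzero constant times a power of $t-\theta$, the entries of $\Psi$ are entire, and
\[
 \Psi^{(-1)}=\Phi\Psi .
\]
As in \cite{Pap,CPY}, the entries of $\Psi(\theta)$ are called \emph{periods}. They define the field $\cP$. By taking direct sums, any finite subset of $\cP$ is algebraic over a single field $k(\Psi(\theta))$.

Choose $U\in\Mat_r(\ok[t])$ with $\|\Psi^{-1}U-\Id\|<1$, and put
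\[
 M_N=\bigl(\Phi^{(1)}\cdots\Phi^{(N)}U^{(N)}\bigr)(\theta),\qquad
 \Theta=U^{-1}\Phi^{(1)}U^{(1)} .
\]
The entries of $M_N$ have height $O(q^N)$. The matrix $\Psi'=U^{-1}\Psi$ is analytic on a disc of radius greater than $1$, on which its distance to $\Id$ is less than $1$. So $\Psi'^{(N)}(\theta)\to\Id$. Since $\Psi(\theta)=M_N\Psi'^{(N)}(\theta)$, we get $M_N\to\Psi(\theta)$.

Next, $\Theta=\Psi'(\Psi'^{(1)})^{-1}$ satisfies $\|\Theta-\Id\|<1$, and $\det U$ is a unit of $\TT$. Hence $\Theta=(\Id+\Theta_1)/(1+\Theta_0)$, where the matrix $\Theta_1$ and the scalar $\Theta_0$ are polynomials in $t$ of norm less than $1$. For large $N$,
\begin{equation}\label{E:RecM}
 M_{N+1}=M_N\Theta^{(N)}(\theta).
\end{equation}

\subsection{The associated series}\label{S:Assoc}
From now on $K$ contains the coefficients of $\Phi$ and $U$, and all arguments are taken in $K$. Each $\alpha\in K$ is the value at $\varpi$ of a series $\alpha(u)\in\FF_Q((u))$ that is algebraic over $\FF_q(u)$. We have $\alpha^{Q^n}=\alpha(u_n)$ and $\sigma\alpha(u)=\alpha(u)^Q$. Write $z=\theta(u)$. The symbol $\theta$ continues to denote a constant.

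We say that a convergent Laurent series \emph{represents} a sequence indexed by $N$ if, for large $n$, its value at $u_n$ is the term of index $N=en$. Then $\sigma$ corresponds to the shift $N\mapsto N+e$.

A \emph{system} consists of $\lambda_N$, the entries of $M_N$, and finitely many sequences $\eps_N(x)$, $G_N(x)$ and $H_N(w)$. We require that it contain $\eps_N(x)$ for every argument $x$ that occurs, and that its set of words be closed under deleting the first letter.

\begin{proposition}\label{P:System}
Every system is represented by a tuple $f$ of power series with coefficients in $K(f(0))$. The value $f(0)$ is the limit of the system, and
\[
 \trdeg_kk(f(0))\ge\trdeg_kk(u,f)-1 .
\]
\end{proposition}

\begin{proof}
Let $N=en+j$ with $0\le j<e$. If $\alpha\in K$ and $|\alpha|<1$, then $\alpha^{q^N}$ is the value at $u_n$ of a series in $u\FF_Q[[u]]$.

Treat the members of the system as indeterminates $W$, and substitute $\ell_N=\lambda_N\ttheta^{-q^{N+1}}$. Then $\ell_N$ and $\psi_N(x)=\ell_N\eps_N(x)$ are given by elements of $\fm(\gamma_0,W)$, for a suitable tuple $\gamma_0$ in $K$. The same holds for \eqref{E:Bi}, because $q^{i+1}/(q-1)>q+\dots+q^i$. By \eqref{E:Gen}, it holds for $S_N(x,s)$.

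So each step of \eqref{E:Rec} and \eqref{E:RecM} has the form $W\mapsto W+g(u_n,W)$ with the entries of $g$ in $\fm(\gamma_0,W)$. The composite of $e$ steps has this form too. Lemma~\ref{L:Interp} now gives $f$.

Let $\kappa$ be a tuple generating $K$ over $\FF_q$. Apply Theorem~\ref{T:Crit} to the series $(\kappa,\kappa(u),f)$, with $\gamma=(\kappa,\gamma_0,f(0))$. Condition (i) comes from Lemma~\ref{L:Interp}, condition (ii) from the recursions, and condition (iii) from the height bounds above.
\end{proof}

We write $M$, $\lambda$, $\ell$, $\eps(x)$, $G(x)$ and $H(w)$ for the representing series. The series $y(x)=\ell\eps(x)$ represents $\psi_N(x)$. The map $x\mapsto y(x)$ is $\FF_q$-linear with kernel $A$.

\section{Algebraic independence of the Carlitz series}\label{S:Carlitz}

\subsection{The difference field}
Let $\Omega$ be an algebraic closure of $\Ci((u))$, with its $u$-adic valuation $\ord$. Extend $\sigma$ to an automorphism of $\Omega$. Then $\ord\sigma g=Q\ord g$. If $\sigma g=g$, then $\ord(g-c)\in\{0,\infty\}$ for every $c\in\Ci$. Since the residue field is $\Ci$, the fixed field of $\sigma$ is $\Ci$.

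Let $B$ be the algebraic closure of $\Ci(u,M,\lambda)$ in $\Omega$. It contains $z$ and $\ell$. The recursions give $\sigma B\subset B$. Equality holds because $B$ has finite transcendence degree over $\Ci$.

Let $\tau_p$ and $\tau$ be the $p$-th and $q$-th power maps, and let $\cD$ be the skew field of fractions of the twisted polynomial ring $B\{\tau_p\}$. It embeds in both $B((\tau_p))$ and $B((\tau_p^{-1}))$, and $\sigma$ acts on it through the coefficients. Every nonzero element of $B\{\tau_p\}$ acts bijectively on $\Omega/B$. So $\Omega/B$ is a left $\cD$-vector space.

For nonconstant $b\in B$ put
\[
 \phi[b]=(b-\theta)^{-1}(\tau-1),\qquad \bt[b]=(\tau-1)^{-1}(b\tau-\theta).
\]
Expanding both sides shows that
\[
 (b^q\tau-\theta)(b-\theta)^{-1}(\tau-1)=(\tau-1)(b-\theta)^{-1}(b\tau-\theta),
\]
that is, $\bt[b^q]\phi[b]=\phi[b]\bt[b]$. Set
\[
 \phi_0=1,\qquad \phi_j=\phi[z^{q^j}]\cdots\phi[z^q],\qquad \phi=\phi_e,\qquad \bt=\bt[z^q].
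\]
Then $\sigma(\bt)\phi=\phi\bt$. The polynomial $\phi_j$ is separable of degree $q^j$. By \eqref{E:Psi}, the series $\phi_j(y(x))$ represents $\psi_{N+j}(x)$. In particular $\sigma y(x)=\phi(y(x))$.

The identities \eqref{E:Psi} also give $(\tau-1)y(\theta x)=(z^q\tau-\theta)y(x)$. Therefore
\begin{equation}\label{E:Action}
 g(\bt)\,y(x)=y(g(\theta)x)\quad\text{in }\Omega/B,\qquad g\in\FF_q(T).
\end{equation}
Taking $x=1$ shows that $y(r)\in B$ for $r\in k$.

\subsection{One irrational argument}

\begin{lemma}\label{L:Height}
If $x\in K\setminus k$, then $y(x)\notin B$.
\end{lemma}

\begin{proof}
Suppose that $y(x)$ is a root of a nonzero polynomial over $\Ci[u,M,\lambda]$. All these series take values in $K$ at the $u_n$. Expanding the constants in a $\ok$-basis of $\Ci$, we find such a polynomial over $\ok[u,M,\lambda]$. Hence $h(\psi_N(x))=O(q^N)$ for $N$ divisible by $e$. We show that in fact $h(\psi_N(x))/q^N\to\infty$.

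Call a prime $P$ of $A$ \emph{good} if $K$ has a valuation $v_P$ above it, normalized by $v_P(P)=1$, such that $0\le v_P(x+a)\le\frac12$ for all $a\in A$. The $a$ with $v_P(x+a)>0$ then lie in at most one class modulo $P$. For $N\ge\deg P$ we have $v_P(D_N)\ge q^{N-\deg P}$, and so
\[
 -v_P(\psi_N(x))\ge\tfrac12q^{N-\deg P}.
\]
It suffices to prove that $\sum q^{-\deg P}$, taken over good primes, diverges.

Suppose first that some $x^{p^i}$ is separable over $k$ and not in $k$. By Chebotarev's theorem, a set of primes of positive Dirichlet density has a place of residue degree greater than $1$ in $k(x^{p^i})$. At almost all such places $x^{p^i}$ generates the residue field extension, so $v_P(x+a)=0$ for all $a$.

Otherwise $x^{p^i}=g\in k\setminus k^p$ for some $i\ge1$. At almost every $P$, the element $g$ is integral and $dg/d\theta$ is a unit. Then $v_P(g+a^{p^i})\le1$ for all $a$, and $P$ is good.
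\end{proof}

\subsection{Several arguments}
The end of the next proof is the usual computation of the endomorphisms of a $t$-motive of rank one.

\begin{lemma}\label{L:End}
If $\omega\in\cD$ and $\sigma(\omega)\phi=\phi\omega$, then $\omega\in\FF_q(\bt)$.
\end{lemma}

\begin{proof}
The solutions $\omega$ form a ring containing $\FF_q$ and $\bt$. The leading coefficient $\alpha$ of $\phi$ has $\ord\alpha>0$. If a nonzero solution has leading term $\beta\tau_p^n$ in $B((\tau_p^{-1}))$, then $\sigma(\beta)\alpha^{p^n}=\alpha\beta^Q$. Taking orders gives $n=0$. The commutator of two solutions has negative degree, so it is zero. Thus $\omega$ commutes with $\FF_q$ and with $\bt$.

Since $\omega$ commutes with $\FF_q$, it lies in $B((\tau^{-1}))$. Write $\mu\omega=\mu'$ with $\mu,\mu'\in B\{\tau_p\}$ and $\mu\ne0$. Separating the exponents of $\tau_p$ modulo $\log_pq$, we may assume that $\mu,\mu'\in B\{\tau\}$.

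Make $\cD$ a $B[T]$-module by letting $B$ act on the left and $T$ act as right multiplication by $\bt$. This module is torsion free. Otherwise $\chi\bt=\beta\chi$ for some $\chi\ne0$ and $\beta\in B$. Comparing lowest terms in $B((\tau_p))$ and highest terms in $B((\tau_p^{-1}))$ would give $\theta^{p^i}=\beta=z^{p^j}$ for some integers $i,j$, which is impossible.

We may therefore work in $B(T)\otimes_{B[T]}\cD$. Left multiplication by $\tau$ is semilinear for the twist $g\mapsto g^{(1)}$ of $B(T)$. The definition of $\bt$ says that $\tau=g_0\cdot1$, where $g_0=(T-\theta)/(T-z^q)$. Hence $B\{\tau\}\subset B(T)\cdot1$.

Right multiplication by $\omega$ is $B(T)$-linear and sends $\mu$ to $\mu'$. So $\omega=g\cdot1$ for some $g\in B(T)$. Computing $\tau\omega$ in two ways gives $g^{(1)}g_0=g_0g$. Thus $g\in\FF_q(T)$ and $\omega=g(\bt)$.
\end{proof}

\begin{proposition}\label{P:Y}
If $1,x_1,\dots,x_m\in K$ are linearly independent over $k$, then $y(x_1),\dots,y(x_m)$ are algebraically independent over $B$.
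\end{proposition}

\begin{proof}
Let $Z\subset\mathbb{G}_a^m$ be the locus of $(y(x_i))_i$ over $B$, and suppose that $d=\dim Z<m$. We first show that $Z$ is a coset, by a count of stabilizers of the kind used in \cite{Hin}.

Let $\Lambda_n=\sigma^{n-1}(\phi)\cdots\sigma(\phi)\phi$ act on each coordinate. It is a separable isogeny, and it extends to an endomorphism of $\mathbb{P}^m$ given by forms of degree $Q^n$. It maps $Z$ onto the conjugate $Z^{\sigma^n}$, which has the same degree as $Z$. By the projection formula, $\Lambda_n|_Z$ has degree $Q^{nd}$. Hence the stabilizer $\mathcal{S}$ of $Z$ contains $Q^{nd}$ points of $\ker\Lambda_n$. The same formula, applied to the identity component of $\mathcal{S}$, bounds this number by $O(Q^{n\dim\mathcal{S}})$. So $\dim\mathcal{S}=d$, and $Z$ is a coset of a proper algebraic subgroup.

Some nonzero additive polynomial is therefore constant on $Z$. This says that the $y(x_i)$ are $\cD$-linearly dependent in $\Omega/B$. Take a shortest relation $\sum\omega_iy(x_i)=0$, with one coefficient equal to $1$. Applying $\sigma$ and then $\phi^{-1}$ gives a relation with coefficients $\phi^{-1}\sigma(\omega_i)\phi$. By minimality it is the same relation.

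Lemma~\ref{L:End} gives $\omega_i=g_i(\bt)$ with $g_i\in\FF_q(T)$. By \eqref{E:Action}, $y(\sum g_i(\theta)x_i)\in B$. This contradicts Lemma~\ref{L:Height}.
\end{proof}

\section{The $\Gamma$-series and the $\zeta$-series}\label{S:Series}

Let $F$ be the algebraic closure in $\Omega$ of $B(y(x):x\in K)$. It is stable under $\sigma$. For $x\in K\setminus k$,
\begin{equation}\label{E:Diff}
 \frac{\sigma G(x)}{G(x)}=\prod_{j<e}\bigl(1+\phi_j(y(x))\bigr),\qquad
 \sigma H(x,s)-H(x,s)=\sum_{j<e}R_{s,j}\Bigl(\frac1{1+\phi_j(y(x))}\Bigr).
\end{equation}
Here $R_{s,j}$ is a polynomial over $B$ of degree exactly $s$, by \eqref{E:Gen} and \eqref{E:Bi}.

\subsection{Standard relations and first order equations}

\begin{lemma}\label{L:Std}
For arguments in $K\setminus k$, the relations \eqref{E:Std} hold for $H(x,s)$ in $\Omega/F$ when $s\ge1$, and for $G(x)$ in $\Omega^\times/F^\times$ when $s=0$. They hold likewise for $\zeta(x,s)$ in $\Ci/\cE$ and for $\Gamma(x)$ in $\Ci^\times/\cE^\times$.

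For every finite subset of $K\setminus k$ there is a finite reduced set $X\subset K$ such that, for each $s$, these relations express the symbols of the subset in terms of those of $X$.
\end{lemma}

\begin{proof}
Translation by $a\in A$ does not change $\psi_N(x)$ or $S_N(x,s)$ for large $N$.

For reflection, we have $\prod_\xi G_N(\xi x)=\eps_N(x)/x$ and
\[
 x^{-s}+\sum_\xi\xi^sH_N(\xi x,s)=\sum_{\deg a<N}(x+a)^{-s}.
\]
The right side is the coefficient of $T^{s-1}$ in $\ell_N/(\psi_N(x)-\psi_N(T))$. So it is represented by an element of $F$. Its limit is the same coefficient of $\tpi/(\be(x)-\be(T))$, which lies in $\cE$.

For multiplication, let $d=\deg g$ and let $b$ run over the polynomials of degree less than $d$. Then
\[
 \sum_bH_N\Bigl(\frac{x+b}g,s\Bigr)=g^s\bigl(H_{N+d}(x,s)-H_d(x,s)\bigr),\qquad
 \prod_b\frac{G_N((x+b)/g)}{G_N(b/g)}=\frac{G_{N+d}(x)}{G_d(x)} .
\]
Replacing $N+d$ by $N$ changes the representing series by a summand in $F$ or a factor in $F^\times$. By reflection, $\prod_bG_N(b/g)$ is a nonzero element of $k$ times the product of the $\eps_N(b/g)$ with $b$ monic. So it is represented by an element of $B^\times$, and its limit is in $\cP^\times$.

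For the last assertion, group the given elements by the line they span in $K/k$. For each line choose $x_1$ such that its elements have the form $\xi g(x_1+r)$, with $\xi\in\FF_q^\times$, $g\in A_+$ and $r\in k$. The multiplication relations remove the factors $g$. Translation restricts $r$ to representatives of $k/A$. Reflection then eliminates the elements with $\xi=1$.
\end{proof}

The next lemma is a characteristic $p$ form of a standard fact on sums and products in difference fields; compare \cite{Karr}.

\begin{lemma}\label{L:Karr}
Let $F_0$ be a field with $\Ci\subset F_0\subset\Omega$ and $\sigma F_0\subset F_0$. Let $g=(g_1,\dots,g_n)$ be a tuple in $\Omega$ that is algebraically dependent over $F_0$.
\begin{enumerate}
\item[(a)] If all $g_i\ne0$ and $\sigma g_i/g_i\in F_0$, then a nontrivial Laurent monomial in the $g_i$ lies in $F_0$.
\item[(b)] If all $\sigma g_i-g_i\in F_0$, then $\Lambda(g)\in F_0$ for some nonzero additive polynomial $\Lambda$ over $\Ci$.
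\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a shortest linear relation among monomials and divide by one of its terms. Applying $\sigma-1$ gives a shorter relation. So every term is fixed by $\sigma$ and lies in $\Ci$.

(b) Put $a=\sigma g-g$. Let $P$ be a monic polynomial over $F_0$ vanishing at $g$, with least leading monomial for a graded monomial order. Minimality gives $P^\sigma(T+a)=P(T)$. Each Hasse derivative $P_\nu$ with $\nu\ne0$ satisfies the same identity, so $P_\nu(g)\in\Ci$. By minimality again, $P_\nu$ is this constant. Hence $P(T+T')=P(T)+\Lambda(T')$, where $\Lambda=P-P(0)$ is additive and has coefficients in $\Ci$.
\end{proof}

\subsection{Depth one}
Since $H(x,s)^p=H(x,ps)$, a nonzero additive polynomial over $\Ci$ in one variable takes a nontrivial linear combination of the $H(x,s)$ to another one involving the same arguments.

\begin{proposition}\label{P:Poles}
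Let $X\subset K\setminus k$ be finite and reduced. Then $F$ contains no nontrivial Laurent monomial in the $G(x)$, $x\in X$. It also contains no nontrivial $\Ci$-linear combination of the $H(x,s)$, $x\in X$, $s\ge1$.
\end{proposition}

\begin{proof}
Suppose that $g\in F$ is such a monomial or combination, and that the argument $x_1$ occurs in it. Let $X_1=X\cap(kx_1+k)$. Choose a $k$-hyperplane $W\subset K$ that contains $k$ but not $x_1$.

\emph{Step 1: reduction to one variable.}
For a suitable $d\in A_+$ we have $X\subset A(x_1/d)+W$. Apply the multiplication relation for $d$ to every element of $X_1$. This changes $g$ by a factor in $F^\times$ or a summand in $F$. The new set $X_1$ is still reduced and still contributes nontrivially to $g$. Renaming $x_1/d$ as $x_1$, we may assume the following.
\begin{itemize}
\item Every $x\in X_1$ has the form $\xi(x_1+r)$ with $\xi\in\FF_q^\times$ and $r\in k$.
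\item Every other $x\in X$ has the form $ax_1+x'$ with $a\in A$ and $x'\in W\setminus k$.
\end{itemize}

Let $Y=y(x_1)$, and let $B'$ be the algebraic closure of $B(y(x'):x'\in W)$. Then $\sigma B'=B'$ and $\sigma Y=\phi(Y)$. By Proposition~\ref{P:Y} and \eqref{E:Action}, $Y$ is transcendental over $B'$.

For $x=ax_1+x'\notin X_1$ and $J$ large, \eqref{E:Psi} gives
\[
 \sigma^Jy(x)=\mu(Y)+\sigma^Jy(x'),\qquad \mu\in B\{\tau\}.
\]
Here $\sigma^Jy(x')\in B'\setminus B$ by Lemma~\ref{L:Height}. So $\sigma^J(1+\phi_j(y(x)))$ is a polynomial in $B'[Y]$ with no root in $B$.

Apply $\sigma^J$ to those factors or terms of $g$ whose argument is outside $X_1$. By \eqref{E:Diff}, we still have $g\in F$. Now $\sigma g/g$, respectively $\sigma g-g$, lies in $B'(Y)$, and $F$ is algebraic over $B'(Y)$. By Lemma~\ref{L:Karr}, after replacing $g$ by a power or by $\Lambda(g)$, we may assume that $g\in B'(Y)$.

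\emph{Step 2: the singular points.}
For $x=\xi(x_1+r)\in X_1$ and $0\le j<e$, the polynomial $1+\phi_j(y(x))$ in $Y$ has the $q^j$ roots
\[
 \Sigma_{x,j}=\{\beta\in B:\phi_j(\beta+y(r))=-\xi^{-1}\}.
\]
For such a root, $\phi_i(\beta+y(r))=0$ for all $i>j$. In particular $\phi(\beta)=-\sigma y(r)$. So $\beta$ determines $r$ modulo $A$, then $j$, and then $\xi$. Thus the sets $\Sigma_{x,j}$ are pairwise disjoint. Let $\Sigma$ be their union.

Since $X_1$ is reduced, at most $q-2$ values of $\xi$ occur for each $r$ modulo $A$. So the number of points of $\Sigma$ in a fiber of $\phi$ is at most
\[
 (q-2)(1+q+\dots+q^{e-1})\le Q-2 .
\]

\emph{Step 3: counting.}
Call $\beta\in B$ \emph{singular} for a rational function of $Y$ if it is a zero or a pole in the multiplicative case, or a pole in the additive case. By \eqref{E:Diff} and Step 1, the singular points of $\sigma g/g$, respectively $\sigma g-g$, lie in $\Sigma$. There is at least one, namely the point of $\Sigma_{x,0}$ for any $x\in X_1$ that occurs in $g$. In the additive case this uses $\deg R_{s,0}=s$.

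Let $\Pi$ be the finite set of singular points of $g$. The singular points of $\sigma g$ form the set $\phi^{-1}(\sigma\Pi)$. So $\Pi$ is nonempty, and $\phi^{-1}(\sigma\Pi)\subset\Pi\cup\Sigma$. Counting fiber by fiber gives
\[
 Q\,\#\Pi\le\#\Pi+(Q-2)\,\#\Pi,
\]
which is impossible.
\end{proof}

\begin{corollary}\label{C:DepthOne}
Let $X'\subset K\setminus k$ be finite, with linearly independent symbols in $U_0$. Let $F_1$ be the algebraic closure of $F(G(x):x\in X')$.
\begin{enumerate}
\item[(a)] The $G(x)$, $x\in X'$, are algebraically independent over $F$.
\item[(b)] If $\cA$ is a free set of letters with arguments in $K$, no nontrivial $\Ci$-linear combination of the $H(a)$, $a\in\cA$, lies in $F_1$.
\item[(c)] If $X\subset K$ is reduced, its symbols are linearly independent in every $U_s$. The $H(x,s)$ with $x\in X$ and $p\nmid s$ are algebraically independent over $F_1$.
\end{enumerate}
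\end{corollary}

\begin{proof}
(a) Otherwise Lemma~\ref{L:Karr}(a) gives a nontrivial monomial in $F$. Rewrite it on a reduced set by Lemma~\ref{L:Std}. It stays nontrivial, because its class in $U_0$ is nonzero. This contradicts Proposition~\ref{P:Poles}.

(b) Suppose such a combination $g$ lies in $F_1$. As in (a), we may assume that its arguments form a reduced set. By Lemma~\ref{L:Karr}(b), we may also assume that $g\in F(G(x):x\in X')$.

Expand $g$ as an iterated Laurent series in the $G(x)$ over $F$, and let $g_0\in F$ be its constant term. The map $\sigma$ multiplies each monomial by an element of $F^\times$, and $\sigma g-g\in F$. Hence $\sigma g_0-g_0=\sigma g-g$. So $g-g_0\in\Ci$ and $g\in F$, contrary to Proposition~\ref{P:Poles}.

(c) A dependence in $U_s$ uses finitely many of the relations \eqref{E:Std}, and we may enlarge $K$ to contain their arguments. Lemma~\ref{L:Std} and Proposition~\ref{P:Poles} then exclude it. For the second assertion, Lemma~\ref{L:Karr}(b) would turn an algebraic dependence into a nontrivial combination of the $H(x,p^is)$ lying in $F_1$. This contradicts (b).
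\end{proof}

\subsection{Arbitrary depth}
The following induction is the usual one for nested sums. See \cite{Bou} for the corresponding statement on the complex Hurwitz multizeta functions.

\begin{proposition}\label{P:Words}
With $\cA$ and $F_1$ as in Corollary~\ref{C:DepthOne}, the series $H(w)$, for all words $w$ in $\cA$, are linearly independent over $F_1$.
\end{proposition}

\begin{proof}
For a letter $a$ and a word $w$, iterating \eqref{E:Rec} gives
\[
 \sigma H(aw)=H(aw)+\bigl(\sigma H(a)-H(a)\bigr)H(w)+\cdots,
\]
where the omitted terms form an $F$-linear combination of the $H(w')$ with $w'$ shorter than $w$.

Suppose that $\sum g_wH(w)=0$ is a nontrivial relation over $F_1$. Choose it with least maximal depth $r$, and then with fewest words of depth $r$. Clearly $r\ge1$. Normalize so that $g_{a_0w_0}=1$ for some word $a_0w_0$ of depth $r$.

Applying $\sigma-1$ gives a smaller relation, so all its coefficients vanish. In depth $r$ this says that $g_w\in\Ci$. The coefficient of $H(w_0)$ then shows that
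\[
 g_{w_0}+\sum_ag_{aw_0}H(a)
\]
is fixed by $\sigma$. Hence $\sum_ag_{aw_0}H(a)\in F_1$, contrary to Corollary~\ref{C:DepthOne}(b).
\end{proof}

\section{Independence of $\Gamma$-values, $\zeta$-values and periods}\label{S:Final}

\subsection{The main theorem}
Keep $\Psi$ and $K$ as in \S\ref{S:Assoc}. Let $1,x_1,\dots,x_m$ be a $k$-basis of $K$, and let $X'$ be as in Corollary~\ref{C:DepthOne}. Put
\[
 E_0=\overline{k(\tpi,\Psi(\theta))},\qquad
 E=\overline{E_0\bigl(\be(x_1),\dots,\be(x_m),\ \Gamma(x):x\in X'\bigr)} .
\]
The functional equation of $\exp_C$ shows that $\be(x)\in E$ for all $x\in K$.

\begin{theorem}\label{T:Spec}
We have $\trdeg_{E_0}E=m+\#X'$.

Moreover, let $\mathcal{W}$ be a finite set of words with arguments in $K\setminus k$, closed under deleting the first letter. If the $H(w)$, $w\in\mathcal{W}$, are linearly independent over $F_1$, then the $\zeta(w)$ are linearly independent over $E$. In all cases,
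\[
 \trdeg_EE(\zeta(w):w\in\mathcal{W})\ge\trdeg_{F_1}F_1(H(w):w\in\mathcal{W}).
\]
\end{theorem}

\begin{proof}
Let $H$ be the column vector $(H(w))_{w\in\mathcal{W}}$, so that $H(0)=(\zeta(w))_w$. Let $f$ consist of $M$, $\lambda$, the $G(x)$ with $x\in X'$, and the $\eps(x)$ with $x$ among the $x_i$, in $X'$, or occurring in $\mathcal{W}$. Both $f$ and $(f,H)$ represent systems, and $E$ is the algebraic closure of $k(f(0))$.

Let $B_1$ and $E_1$ be the algebraic closures in $\Omega$ of $k(u,f)$ and $E((u))$. Then $B_1\subset F_1$, and $B_1\subset E_1$ by Proposition~\ref{P:System}. Put $d_0=\trdeg_kE_0$ and $d_1=\trdeg_{B_1}B_1(H)$.

Power series with algebraically independent constant terms are algebraically independent together with $u$. So $k(u,M,\lambda)$ has transcendence degree at least $1+d_0$ over $k$. Proposition~\ref{P:Y} and Corollary~\ref{C:DepthOne}(a) give $\trdeg_kB_1\ge1+d_0+m+\#X'$. Proposition~\ref{P:System}, applied to $(f,H)$, now gives
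\begin{equation}\label{E:Lower}
 \trdeg_kE(H(0))\ge d_0+m+\#X'+d_1 .
\end{equation}

For the opposite bound, write $\sigma H=CH$, where $C\equiv\Id\pmod u$ has entries in $E[[u]]$. Iterating,
\begin{equation}\label{E:V}
 H=V\,H(0),\qquad V=C^{-1}\sigma(C)^{-1}\sigma^2(C)^{-1}\cdots,
\end{equation}
and $V$ is invertible over $E[[u]]$. The fields $E((u))$ and $\Ci$ are linearly disjoint over $E$. Therefore
\begin{equation}\label{E:Upper}
 \trdeg_EE(H(0))=\trdeg_{E_1}E_1(H(0))=\trdeg_{E_1}E_1(H)\le d_1 .
\end{equation}
Clearly also $\trdeg_kE\le d_0+m+\#X'$. By \eqref{E:Lower}, both upper bounds are equalities. Since $B_1\subset F_1$, this proves the two assertions on transcendence degrees.

Equality in \eqref{E:Upper} says that $E_1$ and $B_1(H)$ are algebraically disjoint over $B_1$. As $B_1$ is algebraically closed, they are linearly disjoint over it. So if the entries of $H$ are linearly independent over $F_1$, they are linearly independent over $B_1$ and hence over $E_1$. By \eqref{E:V} the same holds for the entries of $H(0)$, which are thus linearly independent over $E$.
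\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
The ``only if'' parts of (b) and (c) follow from Lemma~\ref{L:Std}. That lemma also shows that finitely many values $\Gamma(x)$, $x\in\ok\setminus k$, are always algebraic over $\cE(\Gamma(x):x\in X')$ for some finite $X'$ whose symbols are independent in $U_0$.

Any relation contradicting one of the remaining assertions involves finitely many words and finitely many coefficients. We may therefore choose $\Psi$, $K$ and $X'$ so that $K$ contains all the arguments and the coefficients lie in the appropriate field. This is $E_0$ for (a), the algebraic closure of $E_0(\be(x):x\in K)$ for (b), and $E$ for (c) and (d).

Parts (a) and (b) then follow from the first assertion of Theorem~\ref{T:Spec}. For (a), extend $1$ and the given elements to a basis of $K$. For (b), let $X'$ be the given set.

Part (c) follows from Theorem~\ref{T:Spec} and Proposition~\ref{P:Words}. Part (d) follows from Theorem~\ref{T:Spec} and Corollary~\ref{C:DepthOne}(c).
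\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C:Words} and~\ref{C:Count}]
For $q>2$, the sets $\{x_1,\dots,x_m\}$ and $\{x+b/f:\deg b<\deg f\}$ are reduced.

Corollary~\ref{C:Words} follows from (c) and (d), since $\cG$ is algebraically closed and the number of words of weight $n$ is $\sum_r\binom{n-1}{r-1}m^r=m(m+1)^{n-1}$.

For Corollary~\ref{C:Count}, parts (b) and (d) show that the $\Gamma(x+b/f)$ and the $\zeta(x+b/f,n)$ with $n\le s$ and $p\nmid n$ are algebraically independent over $\cP\supset E_{f,s}$. There are $q^{\deg f}(1+s-\lfloor s/p\rfloor)$ of them. By translation and $p$-th powers, they generate all the adjoined values over $\ok$.
\end{proof}

\end{document}
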